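\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=cyan]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{Multiscale Geometry Does Not Detect Lipschitz Surfaces}
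\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jones' Traveling Salesman Theorem decides whether a set lies in a Lipschitz image of an interval from how the set looks in each ball. We show that for every $d\geq 2$ there is no such theorem for Lipschitz images of $[0,1]^d$. Given any positive nondecreasing function $\omega$, we construct Ahlfors $d$-regular sets $E,F\subseteq\R^{d+1}$ and a measure preserving bijection between them that takes cubes to cubes. In balls of any radius $R\le 1$ about corresponding points, the two sets agree up to a translation and an error $\omega(R)$. Yet $E$ lies in one Lipschitz image of $[0,1]^d$, while $F$ cannot be covered by countably many Lipschitz images, or even by $W^{1,p}$ images with $p>d$.

The construction also gives two doubling measures that agree in the same sense, one $d$-rectifiable and the other purely $d$-unrectifiable. So rectifiability of general measures cannot be characterized by densities, $\beta$-numbers or tangent measures when $d\geq2$.
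\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A Radon measure on $\R^n$ is \emph{$d$-rectifiable} if countably many Lipschitz images of $\R^d$ carry all of its mass. It is \emph{purely $d$-unrectifiable} if it vanishes on every such image. We do not assume absolute continuity with respect to the Hausdorff measure $\cH^d$. Quantitative rectifiability grew out of the discovery that the existence of such coverings can often be read off from measurements made one ball at a time.

The model result concerns curves. For a dyadic cube $Q$, let $\beta_E(3Q)\diam Q$ be the radius of the thinnest neighborhood of a line that contains $E\cap 3Q$.

\begin{theorem}[Jones \cite{Jon90}, Okikiolu \cite{Oki92}]\label{t:jones}
For a bounded set $E\subseteq\R^n$, the least Lipschitz constant of a map $[0,1]\to\R^n$ whose image contains $E$ is comparable to
\[
\diam E+\sum_{Q}\beta_E(3Q)^2\diam Q,
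\]
with constants depending on $n$.
\end{theorem}

Much of this survives in higher dimensions. A closed set $E$ is \emph{Ahlfors $d$-regular} if $\cH^d(E\cap B(\xi,r))\sim r^d$ for $\xi\in E$ and $0<r<\diam E$. David and Semmes \cite{DS91,DS93} found many local criteria for such a set to have big pieces of Lipschitz images. David and Toro \cite{DT12} obtained bi-Lipschitz parametrizations from square sums that measure flatness. Azzam and Schul then proved the following comparison, which we quote in the form given by Azzam and Villa.

\begin{theorem}[\cite{AS18}, {\cite[Theorem 1.3]{AV21}}]\label{t:AS}
Let $E\subseteq\R^n$ be closed, with $\cH^d_\infty(E\cap B(\xi,r))\geq cr^d$ for $\xi\in E$ and $0<r<\diam E$. Let $C_0>1$ and let $\ve>0$ be small. Call a Christ--David cube $Q$ bad if $E$ is not $\ve$-close to any $d$-plane in $C_0B_Q$, in normalized Hausdorff distance. Then for every cube $R$,
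\begin{equation}\label{e:AS}
\cH^d(R)+\sum_{\substack{Q\subseteq R\\ Q\text{ bad}}}\ell(Q)^d\ \sim\ \ell(R)^d+\sum_{Q\subseteq R}\beta^{d,2}_E(3B_Q)^2\ell(Q)^d,
\end{equation}
with constants independent of $R$.
\end{theorem}

Here $B_Q$ is a ball of radius $\ell(Q)$ containing $Q$, and $\beta_E^{d,2}$ is the quadratic mean, with respect to Hausdorff content, of the normalized distance to the best $d$-plane. Azzam and Villa \cite{AV21} showed that the bad cubes in \eqref{e:AS} can be defined by several other conditions of David and Semmes. Villa \cite{Vil19} identified this common quantity with the area of a topologically stable surface containing the set, and Hyde \cite{Hyd20} treated arbitrary sets by modifying the coefficients.

Those surfaces come with no parametrization, and the direct analogue of Theorem \ref{t:jones} has remained open. This is the \emph{Lipschitz image problem}: for $d\geq 2$, characterize the subsets of Lipschitz images of $[0,1]^d$. Sufficient conditions are given in \cite{BK24,BS25}, and the tangents of such images are studied in \cite{BKV26}.

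Its counterpart for measures is the \emph{identification problem} \cite{Bad19}: characterize the $d$-rectifiable Radon measures. Under absolute continuity, this was solved using densities by Preiss \cite{Pre87} and using $\beta$-numbers by Azzam and Tolsa \cite{AT15,Tol15}. For arbitrary measures, Badger and Schul \cite{BS17} solved the case $d=1$. Badger and Naples \cite{BN21} characterized the measures carried by Lipschitz $d$-graphs. All of these answers use quantities attached to balls or cubes.

We show that for $d\geq 2$ neither problem has an answer of this kind, however the quantities are chosen. To state this, let $\cX$ be the space of pairs $(K,\sigma)$, where $K\subseteq\R^n$ is closed, $0\in K$, and $\sigma$ is a Borel measure of mass at most $1$. We use local Hausdorff convergence for $K$ and vague convergence for $\sigma$, so that $\cX$ is compact and metrizable.

\begin{definition}\label{d:coeff}
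A \emph{local coefficient} is a continuous function $\Phi:\cX\times(0,\frac12]\to\R$ such that $\Phi(K,\sigma,r)$ depends only on $r$ and on the restrictions of $K$ and $\sigma$ to $B(0,r)$. For a compact set $E$ with $\cH^d(E)\le 1$ and $\xi\in E$, put
\[
\Phi_E(\xi,r)=\Phi(E-\xi,\cH^d|_{E-\xi},r).
\]
If $\Phi$ does not depend on $K$ and $\mu$ is a probability measure, put $\Phi_\mu(\xi,r)=\Phi(\mu(\xi+\cdot\,),r)$.
\end{definition}

Densities, $\beta$-numbers and dyadic pieces of singular integrals are examples, once their cutoffs are smoothed. No invariance under rotations or dilations is required, so a coefficient may record directions and may change from one scale to the next. Systems of cubes are defined in Section \ref{s:cubes}.

\begin{theorem}\label{t:sets}
Let $2\le d<n$, let $\Phi^1,\Phi^2,\dots$ be local coefficients, and let $\ve:(0,\frac12]\to(0,\infty)$ be nondecreasing. There are compact Ahlfors $d$-regular sets $E,F\subseteq\R^n$ of measure $1$ and an $\cH^d$-preserving Borel bijection $h:E\to F$ with the following properties.
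\begin{enumerate}
\item The map $h$ takes a system of cubes for $E$ onto a system of cubes for $F$.
\item For all $j$, all $\xi\in E$ and $0<r\le 1/(j+1)$,
\[
|\Phi^j_E(\xi,r)-\Phi^j_F(h(\xi),r)|\le\ve(r).
\]
\item The set $E$ lies in a Lipschitz image of $[0,1]^d$, but $F$ does not lie in any countable union of Lipschitz images of $\R^d$.
\item The sums in \eqref{e:AS} are finite for both sets.
\end{enumerate}
\end{theorem}

For instance, take $\ve(r)=r$. The Jones functions $\int_0^{1/2}|\Phi^j(\xi,r)|\frac{dr}{r}$ of the two sets then differ by a bounded amount at corresponding points, so no integrability condition on them characterizes subsets of Lipschitz images. By (1), the two trees of cubes are isomorphic as well, and corresponding cubes carry the same data up to $\ve$. Carleson conditions, stopping times and recursions over the tree therefore fare no better, as long as they tolerate some error at each scale.

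\begin{theorem}\label{t:measures}
Let $2\le d<n$, let $\Phi^1,\Phi^2,\dots$ be local coefficients that do not depend on $K$, and let $\ve$ be as above. There are doubling probability measures $\mu,\nu$ on $\R^n$ and a Borel bijection $h:\spt\mu\to\spt\nu$ with $h_\#\mu=\nu$ and the following properties.
\begin{enumerate}
\item For all $j$, all $\xi\in\spt\mu$ and $0<r\le 1/(j+1)$,
\[
|\Phi^j_\mu(\xi,r)-\Phi^j_\nu(h(\xi),r)|\le\ve(r).
\]
\item For all $\xi\in\spt\mu$, the tangent measures of $\mu$ at $\xi$ are those of $\nu$ at $h(\xi)$.
\item The measure $\mu$ is carried by one Lipschitz image of $[0,1]^d$, and $\nu$ is purely $d$-unrectifiable.
\end{enumerate}
\end{theorem}

These theorems do not exclude every conceivable characterization. They show that a valid one must use more than the tree of cubes and the picture in each ball. In our example the missing information is how fine structures in neighboring cubes fit together.

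Both results come from one construction, which makes no reference to coefficients. We say that $(K,\sigma)$ and $(K',\sigma')$ are \emph{$\delta$-close in $B(0,R)$} if two conditions hold. First, each point of $K\cap B(0,R)$ is within $\delta$ of $K'$, and conversely. Second, $|\int\varphi\,d\sigma-\int\varphi\,d\sigma'|\le\delta$ for every $1$-Lipschitz $\varphi$ that vanishes outside $B(0,R)$.

\begin{mainlemma}
Let $d\geq2$ and let $\omega:(0,1]\to(0,\infty)$ be nondecreasing. There are compact sets $E,F\subseteq\R^{d+1}$, probability measures $\mu$ on $E$ and $\nu$ on $F$, and a Borel bijection $h:E\to F$ such that the following hold.
\begin{enumerate}[(a)]
\item The sets $E$ and $F$ are Ahlfors $d$-regular and have measure $1$. The measures $\mu$ and $\nu$ are doubling, and each gives mass $\gec r^d$ to balls of radius $r\le1$ centered on its support.
\item The map $h$ takes $\cH^d|_E$ to $\cH^d|_F$, $\mu$ to $\nu$, $\spt\mu$ onto $\spt\nu$, and a system of cubes for $E$ onto one for $F$.
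\item For $\xi\in E$ and $0<R\le1$, translate $(E,\cH^d|_E)$ by $-\xi$ and $(F,\cH^d|_F)$ by $-h(\xi)$. The resulting pairs are $\omega(R)$-close in $B(0,R)$. The same holds for $(E,\mu)$ and $(F,\nu)$.
\item There is a Lipschitz map $[0,1]^d\to\R^{d+1}$ whose image contains $E$.
\item If $p>d$ and $f\in W^{1,p}_{\rm loc}(\R^d;\R^{d+1})$ is continuous, then $\nu(f(\R^d))=0$.
\end{enumerate}
The constants in (a), (b) and (d) depend only on $d$.
\end{mainlemma}

By (e), the two theorems also hold for every class of parametrizations between Lipschitz and $W^{1,p}$.

Here is the idea when $d=2$. Start with a flat strip and cut it into tiny squares. In each square, lift a family of far thinner parallel strips to alternating heights, tilted by a small angle $\pm\beta$ relative to the old strip. Then repeat inside each new strip.

In $E$ the sign of the tilt alternates from column to column. The thin strips join up into long zigzags, and $E$ lies in a bent copy of the product of an interval with a rectifiable curve. In $F$ the sign alternates from row to row. The thin strips now form a herringbone pattern that runs across the old strip and divides it into separated compartments. By the Sobolev inequality, a parametrization must spend a definite amount of its domain on the gaps around each compartment, and these amounts have infinite sum.

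One pattern turns into the other when two squares in each $2\times2$ block are exchanged. No ball detects the exchange, because a ball that meets the contents of two squares is far too large to resolve them.

Some of the ingredients have precedents. An unpublished example of Alberti and Cs\"ornyei, mentioned in \cite{BS25}, shows that for $d\ge 2$ a Cantor set need not lie in a Lipschitz image of $[0,1]^d$ even if the $d$-th powers of the diameters of its pieces are summable. The volume count in Section \ref{s:noF} is in the same spirit, and we do not claim that such a count is new. Oscillations on widely separated scales were used by Burago and Kleiner \cite{BuK98} and McMullen \cite{McM98} to obstruct bi-Lipschitz maps. The distinction between compatible and incompatible layers is familiar from the theory of microstructure \cite{BJ87}. What is new here is a pair of locally identical sets that lie on opposite sides of the obstruction.

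\subsection{Outline}

Section \ref{s:prelim} fixes notation and proves a lemma on Sobolev maps. Section \ref{s:main} proves the Main Lemma. In Section \ref{s:general} we show that the closeness in part (c) controls any countable family of local coefficients. Theorems \ref{t:sets} and \ref{t:measures} are deduced in Section \ref{s:app}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

The inequality $a\lec b$ means $a\le Cb$, and $a\sim b$ means $a\lec b\lec a$. Unless we say otherwise, $C$ depends only on $d$, and also on $p$ when a Sobolev exponent is present. Balls are open, $|A|$ is Lebesgue measure, and $\cH^d$ agrees with Lebesgue measure on $d$-planes. A measure is \emph{doubling} if $\mu(B(\xi,2r))\lec\mu(B(\xi,r))$ for all $\xi\in\spt\mu$ and $r>0$.

\subsection{Cubes}\label{s:cubes}

A \emph{system of cubes} for a compact Ahlfors $d$-regular set $E$ of diameter $\sim1$ is a sequence of Borel partitions $\cD_0,\cD_1,\dots$ of $E$, each refining the previous one, such that
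\[
\diam Q\lec 2^{-j}\quad\text{and}\quad\cH^d(Q)\sim2^{-jd}\qquad\text{for }Q\in\cD_j.
\]
We call $2^{-j}$ the size of $Q$. By the constructions of David \cite{Dav88} and Christ \cite{Chr90}, a compact set that is Ahlfors $d$-regular at scales below $r_0$ has such partitions for all sizes $2^{-j}\le r_0$. The constants depend only on the regularity constants and the ambient dimension.

\subsection{Sobolev maps}

Let $p>d$. Let $f\in W^{1,p}_{\rm loc}(\R^d;\R^{d+1})$ be continuous and equal to a constant $\xi_\infty$ outside a compact set. For Borel sets $U$ not containing $\xi_\infty$, define
\[
V(U)=|f^{-1}(U)|,\qquad W(U)=\int_{f^{-1}(U)}|\nabla f|^p,\qquad G(U)=V(U)^{\frac1d-\frac1p}W(U)^{\frac1p}.
\]
The function $G$ is finite and monotone. By H\"older's inequality,
\begin{equation}\label{e:super}
\sum_iG(U_i)^d\le G\Big(\bigcup_iU_i\Big)^d\qquad\text{for disjoint sets }U_i.
\end{equation}

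\begin{lemma}\label{l:gap}
Let $U$ and $M$ be disjoint Borel sets not containing $\xi_\infty$, and suppose that $U$ meets $f(\R^d)$. Let $\varphi:\R^{d+1}\to[0,1]$ be $\frac1r$-Lipschitz, with $\varphi=1$ on $U$ and $\varphi(\xi_\infty)=0$. If $\varphi$ takes only finitely many values outside $M$, then
\[
G(U\cup M)\geq G(U)+cr,\qquad c=c(d,p)>0.
\]
\end{lemma}

\begin{proof}
The function $u=\varphi\circ f$ is continuous and compactly supported, and $|\nabla u|\le|\nabla f|/r$ almost everywhere. The gradient of a Sobolev function vanishes almost everywhere on each level set, so $\nabla u=0$ almost everywhere outside $f^{-1}(M)$.

The Sobolev inequality $\|u\|_{d/(d-1)}\lec\|\nabla u\|_1$ and H\"older's inequality give
\begin{equation}\label{e:sob1}
rV(U)^{1-\frac1d}\lec V(M)^{1-\frac1p}W(M)^{\frac1p}.
\end{equation}
Next, $|u(x)|\lec\int|\nabla u(y)||x-y|^{1-d}\,dy$ for every $x$. Since $u$ takes the value $1$, H\"older's inequality gives
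\begin{equation}\label{e:sob2}
r\lec V(M)^{\frac1d-\frac1p}W(M)^{\frac1p}=G(M).
\end{equation}

If $G(U)\le G(M)/2$, then $G(U\cup M)\geq G(M)\geq G(U)+G(M)/2$, and \eqref{e:sob2} finishes the proof. Otherwise $G(U)\gec r$. Put $X=V(M)/V(U)$ and $Y=W(M)/W(U)$. Then \eqref{e:sob1} says that $X^{1-1/p}Y^{1/p}\gec r/G(U)$, so $\max(X,Y)\gec r/G(U)$. As $r/G(U)\lec1$, we get
\[
G(U\cup M)=G(U)(1+X)^{\frac1d-\frac1p}(1+Y)^{\frac1p}\geq G(U)\Big(1+\frac{cr}{G(U)}\Big).\qedhere
\]
\end{proof}

\section{Proof of the Main Lemma}\label{s:main}

We may assume that $\omega(R)\le R$. Write points as $\xi=(x,y,z)\in\R\times\R^{d-1}\times\R$, and call $z$ the height. Let $\pi$ be the projection that forgets the height, and let $v=(1,0,\dots,0)\in\R^{d-1}$.

\subsection{Parameters}

Put $\kappa=1+\frac1{3d}$. Fix dyadic rationals $\alpha_k,\sigma_k\in(0,\frac14)$ for $k\geq0$, depending only on $d$, such that
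\[
\alpha_k\sim(k+1)^{-2/3}\qquad\text{and}\qquad\sum_k\Big|\sigma_k-\frac{\kappa}{k+1}\Big|<\infty.
\]
Let $b_k=\prod_{l<k}(1-\sigma_l)$ and $a_k=b_k^{d-1}$. Then $b_k\sim(k+1)^{-\kappa}$. Since $\frac23+(d-1)\kappa<d$,
\begin{equation}\label{e:series}
\sum_k b_k<\infty,\qquad\sum_k\alpha_k^2<\infty,\qquad\sum_k(\alpha_ka_k)^{1/d}=\infty.
\end{equation}

The admissible slopes are given by $\Theta_0=\{\frac12\}$ and
\[
\Theta_{k+1}=\{\theta\pm\beta_k(\theta):\theta\in\Theta_k\},\qquad\beta_k(\theta)=\alpha_k\theta(1-\theta).
\]
Each $\Theta_k$ is a finite set of dyadic rationals in $(0,1)$.

Let $\eta>0$ be a small constant depending on $d$. We choose powers of two
\[
1=L_0=w_0>m_0>q_0>c_0>L_1>w_1>m_1>q_1>c_1>L_2>\cdots
\]
in this order. From $m_0$ on, each term with index $k$ is at most $\eta2^{-k}$ times the term before it. We also require, for all $\theta\in\Theta_k$,
\begin{gather}
L_k\geq 12w_k/\beta_k(\theta)\quad\text{if }k\geq1,\label{e:long}\\
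\sigma_kw_k/2\in2q_k\Z,\qquad\beta_k(\theta)q_k\in2w_{k+1}\Z,\label{e:divide}\\
q_k\le\eta\,\omega(m_k/100),\qquad\delta_k:=\frac{L_{k+1}}{q_k}+\frac{w_{k+1}}{L_{k+1}}\le\eta\,\omega(c_k/100).\label{e:small}
\end{gather}
All of this is achieved by taking each term small enough in terms of the earlier ones.

\subsection{Tubes}

A \emph{$k$-tube of slope $\theta\in\Theta_k$} is a translate $T$ of
\[
\{(x,u+\theta xv,0):0\le x\le L_k,\ u\in[0,w_k]^{d-1}\}.
\]
It is a horizontal $d$-dimensional parallelepiped. We use $(x,u)$ as coordinates on $T$, and extend them to $\R^{d+1}$ by ignoring the height. Since $0<\theta<1$, these coordinates distort horizontal distances by a factor of at most $2$.

The grid of side $q_k$ in the coordinates $(x,u)$ divides $T$ into \emph{cells}, indexed by $(i,j)\in\Z\times\Z^{d-1}$. We take the cells half open, and add the remaining faces of $T$ to the adjacent cells, so that the cells partition $T$. A cell is a \emph{slot} if it lies in
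\[
[0,L_k]\times[\sigma_kw_k/2,\ w_k-\sigma_kw_k/2]^{d-1}.
\]
A slot is \emph{inner} if it lies in the box obtained by moving each face of this box inward by $m_k$. The \emph{core} of a slot is the concentric closed cube of side $q_k-2c_k$.

A \emph{block} consists of four cells with $i\in\{2a,2a+1\}$ and $j_1\in\{2b,2b+1\}$, the other indices being fixed. By \eqref{e:divide}, the slots form a union of blocks, and so do the inner slots.

Suppose a slot has been given a sign $s=\pm1$. Let $(x',u')$ be the coordinates $(x,u)$ measured from its corner, and write $\beta=\beta_k(\theta)$, $L'=L_{k+1}$ and $w'=w_{k+1}$. For $l\in\Z$ and $\iota\in\Z^{d-1}$, consider the set
\begin{equation}\label{e:shadow}
l(L'+w')\le x'\le l(L'+w')+L',\qquad u'-s\beta x'v\in w'\big(\iota+[0,1]^{d-1}\big).
\end{equation}
Those sets \eqref{e:shadow} that are contained in the core are called \emph{shadows}. Raise each shadow by the height
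\begin{equation}\label{e:height}
w'\Big(1+\sum_{t=1}^{d-1}2^{t-1}\one_{\{\iota_t\text{ odd}\}}\Big).
\end{equation}
The result is a $(k+1)$-tube of slope $\theta+s\beta$, which we call a \emph{child} of the slot and of $T$. Up to translation, the family of children of a slot depends only on $k$, $\theta$ and $s$.

The shadows of one slot with a given $l$ fill a parallelepiped of length $L'$ whose other sides are $\sim q_k$. Altogether the shadows cover all but a fraction $\lec\delta_k$ of the core.

\subsection{Constructing the two sets}

Let $T_0$ be the $0$-tube with a corner at the origin. Starting from $T_0$ and taking children repeatedly, we build two families of tubes. They differ only in the rule for the sign of the slot $(i,j)$:
\begin{equation}\label{e:rules}
\text{for }E:\ \ s=(-1)^i,\qquad\qquad
\text{for }F:\ \ s=\begin{cases}(-1)^{j_1}&\text{if the slot is inner},\\(-1)^i&\text{otherwise.}\end{cases}
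\end{equation}
Under either rule, half of the slots of each tube have each sign. The definitions below are made for $E$, and they are made for $F$ in the same way.

Two children of a slot whose shadows touch have different heights, by \eqref{e:height}. The remaining pairs of children are separated horizontally. By induction on $k$,
\begin{equation}\label{e:sep}
\text{each $k$-tube is at distance $\geq w_k/2$ from every other $l$-tube with $l\le k$.}
\end{equation}

The \emph{flat part} $P(T)$ of a tube is the closure of what is left of $T$ when its shadows are removed. Each infinite chain of successive children converges to a point, and we let $E_\infty$ be the set of these points. Define
\[
E=E_\infty\cup\bigcup_TP(T).
\]
This is a disjoint union. It is compact, because each tube has finitely many children.

Let $E(T)$ be the part of $E$ that comes from $T$ and its descendants. For a cell $S$ of $T$, let $E(S)$ be the union of $P(T)\cap S$ and the sets $E(T')$ for the children $T'$ of $S$. If $T$ is a $k$-tube, then
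\begin{equation}\label{e:above}
\pi(E(T))=\pi(T),\quad\text{and $E(T)$ lies at height at most $2^dw_{k+1}$ above $T$.}
\end{equation}

To define $\mu$, give $E(T_0)$ mass $1$. Divide the mass of each tube equally among its slots, and the mass of each slot equally among its children. The support of $\mu$ is $E_\infty$. The same procedure gives $\nu$, with support $F_\infty$. We abbreviate $\mu(E(T))$ to $\mu(T)$ and $\nu(F(T))$ to $\nu(T)$.

We now match the two families. Match $T_0$ with itself, and suppose that $T$ has been matched with a translate $T^*$. A cell $S$ of $T$ is matched with the cell $S^*$ of $T^*$ that has the same index, with one exception. If $S$ is an inner slot and $i+j_1$ is odd, then $S^*$ is the other cell of the same block with $i+j_1$ odd. By \eqref{e:rules}, matched slots have the same sign. So the translation from $S$ to $S^*$ takes the children of $S$ to those of $S^*$, and we match the children accordingly.

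For $\xi\in E$, put $\tau_0=0$. If $\xi\in E(S)$ for a cell $S$ of a $k$-tube, define $\tau_{k+1}$ by $S^*=S+\tau_{k+1}$. If there is no such cell, put $\tau_{k+1}=\tau_k$. Then $|\tau_{k+1}-\tau_k|\lec q_k$, and we define $h(\xi)=\xi+\lim_k\tau_k$. Thus
\begin{equation}\label{e:tau}
|h(\xi)-\xi-\tau_k|\lec q_k.
\end{equation}
The map $h$ translates each $P(T)\cap S$ onto $P(T^*)\cap S^*$, and it takes the limit of a chain to the limit of the matched chain. Hence it is a Borel bijection from $E$ to $F$, with $h(E_\infty)=F_\infty$ and $h_\#\mu=\nu$.

\subsection{Size estimates}

\begin{lemma}\label{l:size}
Part (a) of the Main Lemma holds. The $k$-tubes of either family have total measure $\sim a_k$, and $\mu(T)$, respectively $\nu(T)$, is comparable to $\cH^d(T)/a_k$ for each $k$-tube $T$.
\end{lemma}

\begin{proof}
The argument is the same for both sets. The slots of a $k$-tube cover the fraction $(1-\sigma_k)^{d-1}$ of it. The shadows cover the fraction $1-O(\eta2^{-k})$ of each slot. Multiplying these fractions gives the statements about tubes.

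By \eqref{e:above}, $E_\infty$ is covered by $\lec a_kw_k^{-d}$ balls of radius $w_k$, so $\cH^d(E_\infty)=0$. The flat parts are horizontal, and their projections cover almost every point of $\pi(T_0)$ exactly once. Therefore
\begin{equation}\label{e:push}
\pi_\#(\cH^d|_E)=\cH^d|_{\pi(T_0)}.
\end{equation}
This gives $\cH^d(E)=1$ and the upper regularity bound.

For the lower bound, let $\xi\in E$ and $w_{k+1}<r\le w_k$. Suppose first that $\xi\in E(T)$ for a $k$-tube $T$. Then $\pi(T)\cap B(\pi\xi,r)$ has measure $\gec r^d$, and by \eqref{e:above} the part of $E(T)$ over this set lies in $B(\xi,Cr)$.

Otherwise $\xi\in P(T)\c S$ for a cell $S$ of an $l$-tube $T$ with $l<k$. The shadows in $S$ form parallelepipeds that are separated from one another by slabs of thickness $w_{l+1}$. They are at distance $\gec c_l$ from the boundary of $S$. It follows that
\begin{equation}\label{e:fat}
\cH^d\big(P(T)\cap S\cap B(\zeta,r)\big)\gec r^d\qquad\text{for }\zeta\in\overline{P(T)\cap S},\ r\le w_{l+1}.
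\end{equation}
Since $r\le w_k\le w_{l+1}$, this completes the proof of regularity.

It remains to show that
\begin{equation}\label{e:density}
\mu(B(\xi,r))\sim r^d/a_k\qquad\text{for }\xi\in E_\infty,\ w_{k+1}\le r\le w_k,
\end{equation}
since $a_{k+1}\sim a_k\le1$. Cut each $(k+1)$-tube into pieces of length $w_{k+1}$. Each piece carries mass $\sim w_{k+1}^d/a_k$, and the projections of the pieces have disjoint interiors. This gives the upper bound.

For the lower bound, let $T$ be the $k$-tube with $\xi\in E(T)$. The shadows of $T$ cover a subset of $B(\pi\xi,r/2)$ of measure $\gec r^d$. For $r\lec L_{k+1}$, this is because the shadows with a given $l$ fill a parallelepiped. For larger $r\lec q_k$, they fill most of the core near $\pi\xi$. For still larger $r$, the slots fill a box with sides at least $w_k/2$. This proves the lower bound for $r\geq Cw_{k+1}$. For the remaining radii, use the ball of radius $w_{k+1}$ and the case $k+1$.
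\end{proof}

\begin{lemma}
Part (b) of the Main Lemma holds.
\end{lemma}

\begin{proof}
The map $h$ is a piecewise translation on the flat parts, so it preserves $\cH^d$. We need a system of cubes for $E$ such that $\diam h(Q)$ is at most a constant times the size of $Q$. For each $k$-tube $T$, we partition parts of $E(T)$ as follows, according to the dyadic size $\ell$.

\smallskip
\emph{Case 1: $q_k\le\ell\le w_k$.} For each dyadic cube of side $\ell$ in the coordinates of $T$, take the union of the sets $E(S)$ over the cells $S$ that it contains.

\smallskip
\emph{Case 2: $\ell\le w_{k+1}$.} For each cell $S$, the closure of $P(T)\cap S$ is regular at these scales, by \eqref{e:fat}. Take nested partitions of it as in Section \ref{s:cubes}, and intersect them with $P(T)\cap S$. The rest of $E(T)$ is partitioned by the rules for the children of $T$.

\smallskip
\emph{Case 3: $w_{k+1}<\ell<q_k$.} The cubes of size $w_{k+1}$ from the first two cases partition each $E(S)$. Mark a point in each of them. Divide $S$ into dyadic cubes of side $\max(\ell,C_1w_{k+1})$, where $C_1$ is a large power of two. Group together the cubes whose marked points lie over the same one of these. Each group has diameter $\lec\ell$. Its projection covers the middle half of the corresponding dyadic cube, so it has measure $\sim\ell^d$.

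\smallskip
These partitions are nested and form a system of cubes. In Case 1, $\tau_k$ is constant on the cube and $q_k\le\ell$. In Case 3, $\tau_{k+1}$ is constant on the cube and $q_{k+1}\le\ell$. In Case 2, $h$ is a translation on the cube. So \eqref{e:tau} gives $\diam h(Q)\lec\ell$ in every case.
\end{proof}

\subsection{Comparing the two sets}

Let $A_k$ be the union of the $k$-tubes and the flat parts of all earlier tubes, in the family for $E$. Let $\mu_k$ be the measure that spreads the mass of each $k$-tube uniformly over the cores of its slots. Define $A_k^*$ and $\nu_k$ in the same way for $F$.

By \eqref{e:above}, the Hausdorff distance between $E$ and $A_k$ is $\lec w_{k+1}\le\delta_k$. If $\varphi$ is $1$-Lipschitz and $|\varphi|\le1$, then
\begin{equation}\label{e:approx}
\Big|\int_E\varphi\,d\cH^d-\int_{A_k}\varphi\,d\cH^d\Big|+\Big|\int\varphi\,d\mu-\int\varphi\,d\mu_k\Big|\lec\delta_k.
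\end{equation}
The first term is bounded using \eqref{e:above} and \eqref{e:push}. For the second, note that the children of a slot have equal masses. Their shadows are congruent, have diameter $\lec L_{k+1}$, and cover all but a fraction $\lec\delta_k$ of the core. The same estimates hold for $F$.

\begin{lemma}\label{l:match}
Let $\xi\in E$ and $k\geq0$.
\begin{enumerate}[(i)]
\item The translate of $(A_k,\mu_k)$ by $\tau_k$ coincides with $(A_k^*,\nu_k)$ in $B(\xi+\tau_k,c_{k-1}/10)$. When $k=0$, they coincide everywhere.
\item The translate of $(A_k,\mu_k)$ by $\tau_{k+1}$ coincides with $(A_k^*,\nu_k)$ in $B(\xi+\tau_{k+1},m_k/10)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) is clear for $k=0$. We show that (i) implies (ii), and that (ii) implies (i) with $k+1$ in place of $k$.

Assume (i). If $\tau_{k+1}=\tau_k$, then (ii) follows at once. Otherwise $\xi+\tau_k$ and $\xi+\tau_{k+1}$ lie over inner slots of the same $k$-tube $T^*$, and they differ by a vector of its grid. Consider the balls of radius $m_k/10$ about these two points. By \eqref{e:sep} and the definition of inner slots, $A_k^*$ coincides with the plane of $T^*$ in both balls. In both, $\nu_k$ coincides with the same periodic measure, namely a constant multiple of $\cH^d$ on the cores. So $(A_k^*,\nu_k)$ in the second ball is the translate of $(A_k^*,\nu_k)$ in the first, and (ii) follows.

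Now assume (ii). One passes from stage $k$ to stage $k+1$ by raising the shadows of the $k$-tubes and moving the mass of each core onto the resulting children.

Suppose $\xi$ lies in the flat part of an $l$-tube with $l<k$. Then $h(\xi)=\xi+\tau_{k+1}$. By \eqref{e:sep}, nothing changes within distance $c_k/10$ of $\xi$ or of $h(\xi)$.

Otherwise $\xi\in E(S)$ for a cell $S$ of a $k$-tube, and $\xi+\tau_{k+1}$ lies over $S^*$. The cores of the other cells are at distance at least $c_k/2$ from $S$. So the only changes within distance $c_k/10$ of $\xi$ are those made in $S$, and likewise for $\xi+\tau_{k+1}$ and $S^*$. Either neither $S$ nor $S^*$ is a slot, or they are slots with the same sign and mass. In both cases the changes agree under translation by $\tau_{k+1}$.
\end{proof}

\begin{lemma}
Part (c) of the Main Lemma holds.
\end{lemma}

\begin{proof}
Put $c_{-1}=100$. Every $R\in(0,1]$ lies in one of the following two ranges for some $k\geq0$.

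If $m_k/100<R\le c_{k-1}/100$, use Lemma \ref{l:match}(i). Together with \eqref{e:tau} and \eqref{e:approx}, it shows that the pairs in (c) are $C(\delta_k+q_k)$-close in $B(0,R)$. By \eqref{e:small}, this error is $\lec\eta\,\omega(m_k/100)\le\eta\,\omega(R)$.

If $c_k/100<R\le m_k/100$, use Lemma \ref{l:match}(ii). The error is now $\lec\delta_k+q_{k+1}\lec\delta_k$, which is at most $\eta\,\omega(c_k/100)\le\eta\,\omega(R)$.

When $\eta$ is small, both errors are at most $\omega(R)\le R$. In particular, all the points involved in these comparisons stay inside the balls of Lemma \ref{l:match}.
\end{proof}

\subsection{Constructing a Lipschitz image that contains $E$}

\begin{lemma}
Part (d) of the Main Lemma holds.
\end{lemma}

\begin{proof}
In the family for $E$, the sign of a slot depends only on its $x$-index. By induction, the projections of the $k$-tubes to the $x$-axis are pairwise equal or disjoint intervals. All $k$-tubes over the same interval have the same slope.

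We define functions $\gamma_k$ on $[0,1]$, starting from $\gamma_0(x)=x/2$. Let $I$ be one of these intervals, with slope $\theta$. On $I$, let $\gamma_{k+1}-\gamma_k$ be the continuous function that vanishes at the left endpoint and has derivative $(-1)^i\beta_k(\theta)$ over the cells with $x$-index $i$. It vanishes at the right endpoint too, since $L_k/q_k$ is even. Outside these intervals, put $\gamma_{k+1}=\gamma_k$.

Then $\gamma_k$ is $1$-Lipschitz, its derivative over a $k$-tube is the slope of that tube, and $|\gamma_{k+1}-\gamma_k|\le q_k$. Hence $\gamma_k$ converges to a $1$-Lipschitz function $\gamma$, and $|\gamma-\gamma_k|\le w_k$.

Next we define families of intervals $\cJ_k$ and heights $\zeta_t(J)$ for $1\le t\le d-1$. Let $\cJ_0=\{[0,1]\}$, with all heights zero. For $J=[a,a+w_k]\in\cJ_k$, put into $\cJ_{k+1}$ every interval $J'=w_{k+1}[\iota,\iota+1]$, $\iota\in\Z$, that is contained in
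\[
[a+\sigma_kw_k/2-q_k,\ a+w_k-\sigma_kw_k/2+q_k].
\]
Call $J$ the parent of $J'$, and set
\[
\zeta_t(J')=\zeta_t(J)+w_{k+1}\big(\one_{\{t=1\}}+2^{t-1}\one_{\{\iota\text{ odd}\}}\big).
\]
The total length of the intervals in $\cJ_k$ is at most $\prod_{l<k}(1-\sigma_l+2q_l/w_l)\lec b_k$.

We claim that each $k$-tube has the form
\begin{equation}\label{e:product}
\Big\{(x,y,z):x\in I,\ y-\gamma_k(x)v\in J_1\times\dots\times J_{d-1},\ z=\sum_t\zeta_t(J_t)\Big\}
\end{equation}
with $J_t\in\cJ_k$. This is true for $k=0$. Suppose it holds for $T$, and consider a slot of $T$ with sign $s$. Over this slot, $\gamma_{k+1}-\gamma_k$ equals $s\beta x'$ or $s\beta x'+\beta q_k$. The numbers $w_k$, $q_k$ and $\beta q_k$ are multiples of $2w_{k+1}$, by \eqref{e:divide}. So $y-\gamma_{k+1}(x)v$ differs from $u'-s\beta x'v$ by a constant vector in $2w_{k+1}\Z^{d-1}$. Thus \eqref{e:shadow} describes a product of intervals of the grid $w_{k+1}\Z$, and the parities of their indices are those that appear in \eqref{e:height}. These intervals belong to $\cJ_{k+1}$, because the shadow lies in a slot and $|\gamma_{k+1}-\gamma_k|\le q_k$. This proves the claim.

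For each $t$, take all the planar segments $3J\times\{\zeta_t(J)\}$ with $J\in\bigcup_k\cJ_k$, where $3J$ is the concentric interval of triple length. Join the midpoint of each segment to the segment of its parent by a vertical segment. Let $\Gamma_t$ be the closure of the union.

The segments added at stage $k$ have total length $\lec b_k$. The points added in taking the closure can be covered, for each $k$, by squares of side $\sim w_k$ whose sides sum to $\lec b_k$. So $\Gamma_t$ is a continuum with $\cH^1(\Gamma_t)\lec\sum_kb_k\lec1$, by \eqref{e:series}. It is therefore the image of a $C$-Lipschitz map $(g_t,g_t^\sharp):[0,1]\to\R^2$; see \cite[Chapter I.1]{DS93}. Define
\[
f(x,s_1,\dots,s_{d-1})=\Big(x,\ \big(g_1(s_1),\dots,g_{d-1}(s_{d-1})\big)+\gamma(x)v,\ \sum_tg_t^\sharp(s_t)\Big).
\]
This map is $C$-Lipschitz on $[0,1]^d$. By \eqref{e:product} and the bound $|\gamma-\gamma_k|\le w_k$, its image contains every tube. The image is compact, so it contains $E$.
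\end{proof}

\subsection{Sobolev images miss $\nu$}\label{s:noF}

From now on all tubes belong to the family for $F$. For a $k$-tube $T$, let $N(T)$ be its open $w_k/10$-neighborhood in $\R^{d+1}$. By \eqref{e:sep}, the sets $N(T)$ for distinct $k$-tubes are at distance at least $w_k/4$ from one another. By \eqref{e:above}, $F(T)\subseteq N(T)$, and $N(T')$ lies in the $w_k/20$-neighborhood of $T$ for each child $T'$. A child is \emph{inner} if it belongs to an inner slot.

Let $T$ be a $k$-tube of slope $\theta$ with $k\geq1$, and write $w=w_k$ and $\beta=\beta_k(\theta)$. By \eqref{e:long}, we can divide $[0,L_k]$ into intervals $K$ whose lengths lie between $12w/\beta$ and $24w/\beta$. Let $x_K$ be the midpoint of $K$. The \emph{group} $\mathscr C_K$ consists of the inner children of $T$ that lie in $\{|x-x_K|\le w/\beta\}$.

Write $\nu(\mathscr C_K)$ for the total mass of the group. The slots of $T$ have equal masses, and $q_k$ and $m_k$ are much smaller than $w$. So Lemma \ref{l:size} gives
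\begin{equation}\label{e:group}
\nu(\mathscr C_K)\sim\frac{w}{\beta L_k}\,\nu(T)\sim\frac{w^d}{\beta a_k},\qquad\sum_K\nu(\mathscr C_K)\gec\nu(T).
\end{equation}

The next lemma is where the rule for $F$ is used. It isolates a group by a function that is constant near every inner child. Put
\[
U_K=\bigcup_{T'\in\mathscr C_K}N(T'),\qquad M_K=\big(N(T)\cap\{|x-x_K|<6w/\beta\}\big)\setminus\bigcup_{T'\text{ inner}}N(T').
\]

\begin{lemma}\label{l:bump}
There is a $C/w$-Lipschitz function $\varphi:\R^{d+1}\to[0,1]$ that equals $1$ on $U_K$, vanishes outside $N(T)$, and takes only finitely many values outside $M_K$.
\end{lemma}

\begin{proof}
Let $Z:\R\to[0,q_k]$ be the continuous function with $Z(0)=0$ and derivative $(-1)^{j}$ on $(jq_k,(j+1)q_k)$. Define
\[
Y=\beta(x-x_K)-Z(u_1).
\]
This is a $C$-Lipschitz function on $\R^{d+1}$.

Consider an inner slot with sign $s$. By \eqref{e:rules}, $Z'=s$ there. Along the long direction of any of its children, $du_1/dx=s\beta$. So the derivative of $Y$ in that direction is $\beta-s\cdot s\beta=0$. Consequently,
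\begin{equation}\label{e:osc}
\text{the oscillation of $Y$ on $N(T')$ is $\lec w_{k+1}$ for every inner child $T'$.}
\end{equation}

Let $\rho:\R\to[0,1]$ be $1$-Lipschitz, with $\rho=1$ on $[-3,3]$ and $\rho=0$ outside $(-4,4)$. Choose a point $\xi_{T'}$ in each inner child. Define $\psi=\rho(Y(\xi_{T'})/w)$ on $N(T')$, and $\psi=0$ on $\{|Y|\geq5w\}$. By \eqref{e:osc} these definitions agree where they overlap.

On each $N(T')$ we have $|\psi-\rho(Y/w)|\lec w_{k+1}/w$, and these sets are at distance at least $w_{k+1}/4$ from one another. Those on which $\psi\neq0$ are at distance $\gec w$ from $\{|Y|\geq5w\}$. Hence $\psi$ is $C/w$-Lipschitz on its domain. Extend it to a $C/w$-Lipschitz function $\R^{d+1}\to[0,1]$.

Let $\chi:\R^{d+1}\to[0,1]$ be $C/w$-Lipschitz, equal to $1$ on the $w/20$-neighborhood of $T$ and to $0$ outside $N(T)$. Put $\varphi=\chi\psi$. The members of $\mathscr C_K$ lie in $\{|Y|\le2w\}$, so $\varphi=1$ on $U_K$. A point outside $M_K$ is outside $N(T)$, or has $|Y|\geq5w$, or lies in $N(T')$ for an inner child $T'$. In the first two cases $\varphi=0$, and in the third $\varphi$ is constant on $N(T')$.
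\end{proof}

For $\xi\in F_\infty$, let $T_k(\xi)$ be the $k$-tube in its chain, and let $\theta_k(\xi)$ be the slope of this tube. For $k\ge1$, let $\Omega_k$ be the set of $\xi\in F_\infty$ such that $T_{k+1}(\xi)$ belongs to one of the groups of $T_k(\xi)$.

\begin{lemma}\label{l:diverge}
For $\nu$-almost every $\xi$, the tube $T_{k+1}(\xi)$ is an inner child for all large $k$, and
\begin{equation}\label{e:diverge}
\sum_{k\geq1}\big(\beta_k(\theta_k(\xi))\,a_k\big)^{1/d}\,\one_{\Omega_k}(\xi)=\infty.
\end{equation}
\end{lemma}

\begin{proof}
The slots of a $k$-tube that are not inner carry a fraction $\lec m_k/w_k\le2^{-k}$ of its mass. The first statement follows from the Borel--Cantelli lemma.

Let $s_k$ be the sign of the slot that contains the shadow of $T_{k+1}(\xi)$. Conditionally on $T_k(\xi)$, it has mean zero under $\nu$. We have
\[
\theta_{k+1}=\theta_k\big(1+s_k\alpha_k(1-\theta_k)\big),\qquad1-\theta_{k+1}=(1-\theta_k)(1-s_k\alpha_k\theta_k).
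\]
Since $\sum\alpha_k^2<\infty$, the martingales $\sum s_k\alpha_k(1-\theta_k)$ and $\sum s_k\alpha_k\theta_k$ are bounded in $L^2$, and they converge almost surely. Taking logarithms shows that $\theta_k$ and $1-\theta_k$ have positive limits almost surely. Thus $\inf_k\beta_k(\theta_k)/\alpha_k>0$ almost surely.

It remains to prove that $\sum t_k\one_{\Omega_k}=\infty$ almost surely, where $t_k=(\alpha_ka_k)^{1/d}\le1$. By \eqref{e:group}, the conditional probability of $\Omega_k$ given $T_k(\xi)$ is at least some $c>0$. Conditioning one generation at a time,
\[
\int\exp\Big(-\sum_{k=1}^Nt_k\one_{\Omega_k}\Big)d\nu\le\prod_{k=1}^N\Big(1-\frac{ct_k}{2}\Big).
\]
The right side tends to zero, by \eqref{e:series}.
\end{proof}

\begin{lemma}
Part (e) of the Main Lemma holds.
\end{lemma}

\begin{proof}
It is enough to show that $\nu(f(B))=0$ for each ball $B$. Choose $\xi_\infty\notin N(T_0)$ and a smooth compactly supported cutoff $\chi$ equal to $1$ on $B$. Replacing $f$ by $\chi f+(1-\chi)\xi_\infty$, we may assume that $f=\xi_\infty$ outside a compact set. Let $G$ be the set function of Section \ref{s:prelim}, and define
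\[
\Psi(T)=\nu(T)^{1-1/d}\,G(N(T))<\infty.
\]

Fix a $k$-tube $T$ with $k\geq1$, and let $\beta$ be as above. Let $\chi_K=1$ if $U_K$ meets $f(\R^d)$, and $\chi_K=0$ otherwise. By Lemmas \ref{l:gap} and \ref{l:bump},
\[
G(U_K\cup M_K)\geq G(U_K)+cw_k\chi_K.
\]
The sets $U_K\cup M_K$, together with the sets $N(T')$ for the inner children that belong to no group, are disjoint subsets of $N(T)$. So \eqref{e:super} and H\"older's inequality give
\[
\Psi(T)\geq\sum_K\nu(\mathscr C_K)^{1-1/d}\big(G(U_K)+cw_k\chi_K\big)+\sum_{\substack{T'\text{ inner}\\ \text{in no group}}}\Psi(T').
\]
The same two inequalities give
\[
\nu(\mathscr C_K)^{1-1/d}G(U_K)\geq\sum_{T'\in\mathscr C_K}\Psi(T').
\]
By \eqref{e:group}, $w_k\,\nu(\mathscr C_K)^{-1/d}\sim(\beta a_k)^{1/d}$. Moreover $\chi_K=1$ whenever $f(\R^d)$ meets $F(T')$ for some $T'\in\mathscr C_K$. Combining these facts,
\begin{equation}\label{e:recursion}
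\Psi(T)\geq\sum_{T'\text{ inner}}\Psi(T')+c\,(\beta a_k)^{1/d}\,\nu\big(F(T)\cap\Omega_k\cap f(\R^d)\big).
\end{equation}

Let $F'(T)$ be the set of $\xi\in F_\infty\cap F(T)$ such that every tube after $T$ in the chain of $\xi$ is an inner child. Iterating \eqref{e:recursion} over the inner children yields
\[
\int_{F'(T)\cap f(\R^d)}\ \sum_{l\geq k}\big(\beta_l(\theta_l)a_l\big)^{1/d}\,\one_{\Omega_l}\,d\nu\lec\Psi(T)<\infty.
\]
By \eqref{e:diverge}, the integrand is infinite almost everywhere. Hence $\nu(F'(T)\cap f(\R^d))=0$. By the first statement of Lemma \ref{l:diverge}, the countably many sets $F'(T)$ cover $\nu$-almost all of $F$.
\end{proof}

All five parts of the Main Lemma are now proved.

\section{A general lemma on local coefficients}\label{s:general}

\begin{lemma}\label{l:coeff}
Let $\Phi^1,\Phi^2,\dots$ be local coefficients and let $\ve:(0,\frac12]\to(0,\infty)$ be nondecreasing. There is a nondecreasing function $\omega:(0,1]\to(0,\infty)$ with the following property. If $0<r\le1/(j+1)$ and $X,X'\in\cX$ are $\omega(2r)$-close in $B(0,2r)$, then
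\[
|\Phi^j(X,r)-\Phi^j(X',r)|\le\ve(r).
\]
\end{lemma}

\begin{proof}
Fix an integer $i\geq2$. We claim that there is $\eta_i>0$ such that, for $j<i$ and $r\in[\frac1{i+1},\frac1i]$, pairs that are $\eta_i$-close in $B(0,2r)$ satisfy
\[
|\Phi^j(X,r)-\Phi^j(X',r)|\le\ve\big(\tfrac1{i+1}\big).
\]
If not, compactness gives a fixed $j$ and convergent sequences $X_m\to X$, $X_m'\to X'$ and $r_m\to r$ that violate this inequality, with $X_m$ and $X_m'$ being $\frac1m$-close in $B(0,2r_m)$. The limits $X$ and $X'$ coincide in $B(0,r)$, so $\Phi^j(X,r)=\Phi^j(X',r)$. This contradicts the continuity of $\Phi^j$, and the claim follows.

Now put $\omega(R)=\min(\eta_2,\dots,\eta_i)$ for $\frac2{i+1}<R\le\frac2i$.
\end{proof}

\section{Applications: Lipschitz images and rectifiable measures}\label{s:app}

We regard $\R^{d+1}$ as a subspace of $\R^n$. Parts (a)--(d) of the Main Lemma are unaffected. Part (e) holds for maps into $\R^n$, as one sees by composing with the orthogonal projection onto $\R^{d+1}$.

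\begin{proof}[Proof of Theorem \ref{t:sets}]
Take $\omega$ from Lemma \ref{l:coeff} and apply the Main Lemma. Statements (1) and (2) follow from (b) and (c). Statement (3) follows from (d) and (e), since $\nu(F)=1$.

For (4), the argument is the same for both sets. Fix $\ve_0\in(0,1)$. Call $(\xi,r)\in E\times(0,1]$ bad if no $d$-plane is within Hausdorff distance $\ve_0r$ of $E$ in $B(\xi,r)$. Given such a pair, choose $k$ with $w_{k+1}\le c\ve_0r<w_k$, where $c$ is a small constant.

Suppose that the disc $B(\pi\xi,2r)$ misses the boundary of $\pi(T)$ for every $l$-tube $T$ with $l\le k$. Then the part of $A_k$ over this disc is a single horizontal disc. By \eqref{e:above}, the part of $E$ over it is within Hausdorff distance $2^dw_{k+1}$ of that horizontal disc, so $(\xi,r)$ is not bad.

Hence for each bad pair there is an $l$-tube $T$ with $r\lec w_l/\ve_0$ and $\dist(\pi\xi,\partial\pi(T))<2r$. For such $r$, the $2r$-neighborhood of $\partial\pi(T)$ has measure $\lec_{\ve_0}(r/w_l)\cH^d(T)$. By \eqref{e:push} and Lemma \ref{l:size},
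\[
\iint_{\{\text{bad pairs}\}}d\cH^d(\xi)\,\frac{dr}{r}\lec_{\ve_0}\sum_T\cH^d(T)\lec\sum_la_l<\infty.
\]
Choose $\ve_0$ small in terms of the parameters of Theorem \ref{t:AS}. If $Q$ is a sufficiently small bad cube, then $(\xi,r)$ is bad for all $\xi\in Q$ and $4C_0\ell(Q)\le r\le8C_0\ell(Q)$. So the left side of \eqref{e:AS} is finite, and by Theorem \ref{t:AS} the right side is finite too.
\end{proof}

\begin{remark}
The set $F_\infty$ is $\cH^d$-null, but the obstruction cannot be removed by discarding a null set. Since $F$ is Ahlfors regular, a compact set that contains $\cH^d$-almost all of $F$ contains $F$. So no Lipschitz image of $[0,1]^d$ contains almost all of $F$. Likewise, by the Arzel\`a--Ascoli theorem, the Lipschitz constants needed to cover the polyhedral sets $A_k^*$ tend to infinity. The sets $A_k$ are all covered by one map.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:measures}]
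Take $\omega$ from Lemma \ref{l:coeff}, and decrease it so that $\omega(R)\le R^{d+2}$. Apply the Main Lemma and restrict $h$ to $\spt\mu$. Statement (1) follows from (c), and statement (3) from (d) and (e).

For (2), fix $\xi\in\spt\mu$. Let $\varphi$ be a Lipschitz function with compact support. By (c), as $r\to0$,
\[
\Big|\int\varphi\Big(\frac{\zeta-\xi}{r}\Big)d\mu(\zeta)-\int\varphi\Big(\frac{\zeta-h(\xi)}{r}\Big)d\nu(\zeta)\Big|\lec_\varphi r^{d+1}.
\]
By (a), both measures give mass $\gec r^d$ to every ball of radius $r$ centered on their supports. So if constants $\lambda_m$ normalize a convergent sequence of blow-ups of either measure at radii $r_m\to0$, then $\lambda_mr_m^d$ is bounded. The displayed difference, multiplied by $\lambda_m$, therefore tends to zero. The blow-ups of the other measure at the same radii, with the same normalization, have the same limit.
\end{proof}

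\end{document}
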